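\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools,enumerate,hyperref}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Suitable Euler flows in bounded domains]{Global suitable weak solutions\\ of the Euler equations in bounded domains\\ and the failure of weak--strong uniqueness}
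\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the incompressible Euler equations in a smooth bounded domain of dimension two or three. We prove that any smooth initial velocity that is nonzero at some point of the boundary can be joined to any smooth velocity of smaller energy by a bounded weak solution that satisfies the local energy inequality up to the boundary. This solution conserves energy locally in the interior, so all the dissipation takes place on the wall. The proof uses a Reynolds stress localized in a small region attached to the wall, where it need not be in equilibrium, and a convex integration scheme that preserves the local energy balance. We give two applications. First, an open and dense set of smooth data admits global weak solutions that satisfy the local energy inequality, regardless of whether the classical solution blows up. Second, a classical solution is unique among admissible weak solutions if and only if it vanishes on the boundary.
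\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Since De Lellis and Sz\'ekelyhidi~\cite{DS09,DS13} brought the ideas of Nash~\cite{Nash} into fluid mechanics, convex integration has produced a large supply of weak solutions of the Euler equations
\[
\partial_tu+\Div(u\otimes u)+\nabla p=0\,,\qquad \Div u=0\,,
\]
including the non-conservative flows predicted by Onsager~\cite{Isett18,BDSV}. Here $u$ is the velocity and $p$ is the pressure. We are concerned with a fluid that fills a bounded domain $\Omega\subset\RR^n$, $n\in\{2,3\}$, with smooth boundary and outer normal~$\nu$. The wall is impermeable, so $u\cdot\nu=0$ on~$\partial\Omega$.

The Cauchy problem becomes much more rigid when the energy is not allowed to exceed its initial value. Weak solutions with this property are called admissible. In the absence of boundaries, they agree with the classical solution for as long as the latter exists~\cite{Lions,BDS}, so the data that have many admissible solutions are either rough~\cite{DS10,Sz11,SW,DRS,CZZ} or lose uniqueness only after a singularity. On the torus, the existence of a global admissible solution for every $L^2$ datum was established very recently~\cite{Torus}.

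A finer condition is the local energy inequality, proposed by Duchon and Robert~\cite{DR} in analogy with suitable solutions of the Navier--Stokes equations. Non-classical solutions that satisfy it have been constructed in~\cite{DS10,Isett22,DK,GK,GKN,BMT}. As far as we know, none of these constructions starts from a prescribed smooth velocity.

Walls change the picture. Bardos, Sz\'ekelyhidi and Wiedemann~\cite{BSW} found a rotational flow in a planar annulus for which weak--strong uniqueness fails. A constant flow in a flat channel behaves in the same way~\cite{Sz11,VY}. Both examples come from a symmetry that reduces the problem to one space variable. In the positive direction, uniqueness is restored if the weak solution is continuous near the boundary~\cite{BSW,Wiedemann}. Likewise, local conservation of energy in the interior implies global conservation under additional hypotheses near the wall~\cite{BTW,DN}. To our knowledge, these results leave three basic questions open:
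\begin{enumerate}
\item {\em Existence:}\/ Does a given smooth datum in a three-dimensional domain have a global weak solution that satisfies the local energy inequality?
\item {\em Uniqueness:}\/ Which classical solutions are unique among admissible weak solutions, or among those that satisfy the local energy inequality?
\item {\em Dissipation at the wall:}\/ Can a bounded flow lose energy at the boundary while conserving it locally in the interior?
\end{enumerate}

\subsection{Main result}

In this paper we answer the second question completely and the third one affirmatively. We also give a positive answer to the first one for every datum whose classical solution slips along the wall at some time. All three answers follow from one theorem, which says that the only constraint on the future of a slipping flow is that its energy cannot increase.

Let us first fix the notions of solution. We denote by $H$ the space of fields $u\in L^2(\Omega,\RR^n)$ such that $\int_\Omega u\cdot\nabla\psi=0$ for all $\psi\in C^\infty(\Ob)$. A {\em weak solution}\/ on $[0,T]$ is a weakly continuous map $u:[0,T]\to H$ such that
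\[
\int_0^T\!\!\int_\Omega\big(u\cdot\partial_t\Phi+u\otimes u:\nabla\Phi\big)\,dx\,dt=0
\]
for all divergence-free $\Phi\in C^\infty_c(\Omega\times(0,T),\RR^n)$. It is {\em admissible}\/ if $\norm{u(t)}_{L^2}\leq\norm{u(0)}_{L^2}$ for all~$t$. We call it {\em suitable}\/ if $u\in C([0,T],H)$, both $u$ and an associated pressure~$p$ are bounded, and
\begin{equation}\label{E.lei}
\int_0^T\!\!\int_\Omega\Big[\frac{|u|^2}2\,\partial_t\psi+\Big(\frac{|u|^2}2+p\Big)u\cdot\nabla\psi\Big]\,dx\,dt\geq0
\end{equation}
for all nonnegative $\psi\in C^\infty_c(\Ob\times(0,T))$. The function $\psi$ need not vanish on~$\partial\Omega$, so no energy can enter through the wall. In particular, the energy of a suitable solution is nonincreasing. A {\em classical solution}\/ is one that is $C^\infty$ up to the boundary.

\begin{theorem}\label{T.main}
Let $u_0,u_1\in C^\infty(\Ob)\cap H$. Suppose that $\norm{u_1}_{L^2}<\norm{u_0}_{L^2}$ and that $u_0(x_0)\neq0$ for some $x_0\in\partial\Omega$. Then there are $T>0$ and a suitable weak solution $u$ on $[0,T]$ with $u(0)=u_0$ and $u(T)=u_1$. It has the following properties:
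\begin{enumerate}[\rm(i)]
\item There is a nonnegative function $\mu\in C^\infty(\partial\Omega\times[0,T])$ such that
\begin{multline}\label{E.balance}
\Big[\int_\Omega\frac{|u|^2}2\,\psi\,dx\Big]_0^t=\int_0^t\!\!\int_\Omega\Big[\frac{|u|^2}2\,\partial_t\psi+\Big(\frac{|u|^2}2+p\Big)u\cdot\nabla\psi\Big]\\
-\int_0^t\!\!\int_{\partial\Omega}\mu\,\psi
\end{multline}
for all $\psi\in C^\infty(\Ob\times[0,T])$ and all $t\in[0,T]$.
\item $\norm{u(t)}_{L^2}<\norm{u_0}_{L^2}$ for all $t\in(0,T]$.
\item For small~$t$, $u$ coincides with a smooth field outside the set $\{|x-x_0|\leq3t^3\}$. For $t$ close to~$T$, it is a classical solution.
\end{enumerate}
\end{theorem}

\begin{remark}\label{R.continuous}
There is also a bounded weak solution that is continuous in $\Omega\times[0,T]$, joins $u_0$ to~$u_1$, has nonincreasing energy and satisfies (ii) and~(iii). We do not claim that this one is suitable.
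\end{remark}

\begin{remark}\label{R.scope}
By~\eqref{E.balance}, the local energy equality holds in the interior and all the energy is lost on~$\partial\Omega$. Thus the passage from local to global conservation in~\cite{BTW,DN} does require a hypothesis at the wall. We do not know if this is still so for solutions whose interior regularity is above Onsager's threshold.
\end{remark}

Some comments on the notion of weak solution are in order. Test fields with compact support are the ones used in~\cite{BSW}, and the corresponding identity is the one inherited by strong inviscid limits of Navier--Stokes flows with no-slip conditions. It allows the wall to exert friction on the fluid. If friction is excluded, by admitting all the test fields that are tangent to~$\partial\Omega$, the usual proof of weak--strong uniqueness applies. We do not claim that our solutions are inviscid limits.

\subsection{Applications}

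The first application concerns global existence. We say that a smooth datum {\em slips}\/ if the classical solution that it generates is nonzero at some point of $\partial\Omega$ at some time $t\geq0$ of its lifespan.

\begin{theorem}\label{T.global}
Every $u_0\in C^\infty(\Ob)\cap H$ that slips is the initial datum of infinitely many suitable weak solutions on $[0,\infty)$, each of which vanishes identically after a finite time. The data that slip contain an open and dense subset of $C^\infty(\Ob)\cap H$.
\end{theorem}

The first question above therefore remains open only for those data, if there are any, whose classical solution blows up without ever moving the fluid on the wall.

The second application identifies the exact range of validity of weak--strong uniqueness. The implication from (a) to~(b) is a variant of a standard argument, and the converse is new.

\begin{theorem}\label{T.ws}
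Let $V$ be a classical solution on $\Ob\times[0,T]$. The following are equivalent:
\begin{enumerate}[\rm(a)]
\item $V=0$ on $\partial\Omega\times[0,T]$.
\item $V$ is the only admissible weak solution on $[0,T]$ with datum $V(0)$.
\item $V$ is the only suitable weak solution on $[0,T]$ with datum $V(0)$.
\item $V$ is the only admissible weak solution with datum $V(0)$ that is bounded and continuous in $\Omega\times[0,T]$.
\end{enumerate}
\end{theorem}

\subsection{Strategy of the proof}

Our starting point is the method of Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas~\cite{EPP}. They regard a smooth flow driven by a localized force as a subsolution, by writing the force as $-\Div S$ for a localized symmetric matrix~$S$. They then remove~$S$ by convex integration, without touching the flow outside the support of the stress. The obstruction, identified in~\cite[Section 2.3]{EPP}, is that the total force and torque must vanish. It comes from the identity
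\begin{equation}\label{E.green}
\int_\Omega V\cdot\Div S=-\int_\Omega \nabla V:S+\int_{\partial\Omega}V\cdot S\nu\,.
\end{equation}

We use this method in a region attached to the wall, where the obstruction disappears. Consider a stress of size $s$ in a region of diameter~$r$. The oscillations that realize it have energy of order $sr^n$. In the interior, \eqref{E.green} shows that the stress extracts energy from a smooth flow $V$ at a rate of order $sr^n$ at most, so by Gr\"onwall's inequality it cannot grow from zero. At a point of the wall where $V\neq0$, the last term in~\eqref{E.green} raises this rate to $sr^{n-1}$. This is enough to sustain the growth $s=e^{-1/t}$ when $r=t^3$. With these choices the force is $C^\infty$, so the flow that it drives is given by the classical theory.

To keep track of the local energy balance we include the energy density and its flux among the unknowns, as in~\cite{Isett22,GK}. A {\em state}\/ is a quadruple $Z=(v,M,E,F)$ formed by a vector, a symmetric matrix, a scalar and a vector. Its pressure, Reynolds stress, turbulent energy and turbulent current are
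\begin{equation}\label{E.derived}
\begin{aligned}
p&:=\tfrac1n(\tr M-2E)\,,& R&:=M-v\otimes v-p\Id\,,\\
\rho&:=\tfrac12\tr R=E-\tfrac12|v|^2\,,&\qquad \varphi&:=F-(E+p)v-Rv\,.
\end{aligned}
\end{equation}
The state can be recovered polynomially from $(v,p,R,\varphi)$. When $R$ and $\varphi$ vanish, $M$, $E$ and $F$ are the momentum flux, the energy density and the energy flux of an ideal fluid.

The proof has two independent parts. The first one is the construction of a subsolution (see Definition~\ref{D.sub}):

\begin{theorem}\label{T.sub}
Let $u_0$, $u_1$ and $x_0$ be as in Theorem~\ref{T.main}. There are $T>0$ and a subsolution $Z$ on $\Ob\times[0,T]$ with $v(0)=u_0$ and $v(T)=u_1$, whose turbulent energy~$\rho$ vanishes for $t=0$ and for $t$ close to~$T$. For all small $t>0$, $\rho(\cdot,t)$ is supported in $\{|x-x_0|\leq3t^3\}$ and $\int_{\partial\Omega}F\cdot\nu>0$.
\end{theorem}

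The second part removes $R$ and $\varphi$ by adding a perturbation, that is, a solution of the linear conservation laws that vanishes outside a given open set (see Definition~\ref{D.pert}):

\begin{theorem}\label{T.ci}
Let $Z$ be a smooth and bounded state on a bounded open set $\cU\subset\RR^n\times\RR$. Suppose that $\rho>0$, $R\geq c_0\rho\Id$ and $|\varphi|\leq C_0\rho$ for some constants $c_0,C_0>0$. Then there is a perturbation $W$ in~$\cU$, continuous on~$\cU$, such that the Reynolds stress and the turbulent current of $Z+W$ vanish on~$\cU$. The velocity $u$ of $Z+W$ satisfies
\begin{equation}\label{E.cibound}
|u-v|\leq C\Big(\rho^{1/2}+\frac{|\varphi|}\rho\Big)\qquad\text{on }\cU\,,
\end{equation}
where $C$ depends only on $n$ and~$c_0$.
\end{theorem}

\subsection{Organization of the paper}
Theorem~\ref{T.sub} is proved in Section~\ref{S.sub}. In Section~\ref{S.ci} we reduce Theorem~\ref{T.ci} to an iterative proposition, whose proof occupies Section~\ref{S.pert}. The two results are combined in Section~\ref{S.main} to obtain Theorem~\ref{T.main}, and the applications are derived in Section~\ref{S.app}. Two elementary lemmas are deferred to an appendix.

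\section{Construction of subsolutions}\label{S.sub}

In this section we prove Theorem~\ref{T.sub}. After some preliminaries in Subsection~\ref{SS.general}, we create a small amount of turbulent energy at the wall in Subsection~\ref{SS.spot}. In Subsection~\ref{SS.transport} we show how to spread it over the domain and how to expel it. While it is present everywhere, the velocity can be steered from one field to another, as we show in Subsection~\ref{SS.glue}. The pieces are assembled in Subsection~\ref{SS.assemble}.

\subsection{General strategy}\label{SS.general}

\begin{definition}\label{D.sub}
A state $Z\in C^\infty(\Ob\times[0,T])$ is a {\em subsolution}\/ if
\[
\Div v=0\,,\qquad \partial_tv+\Div M=0\,,\qquad\partial_tE+\Div F=0
\]
in~$\Omega$, if $v\cdot\nu=0$ and $F\cdot\nu\geq0$ on~$\partial\Omega$, and if there are constants $c_0,C_0>0$ such that
\begin{equation}\label{E.tame}
\rho\geq0\,,\qquad R\geq c_0\rho\Id\,,\qquad|\varphi|\leq C_0\rho\,.
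\end{equation}
\end{definition}

Note that $R$ and $\varphi$ vanish wherever $\rho$ does. We will use the classical local existence theorem~\cite{BB,Temam75,FFT} in the following form:

\begin{proposition}\label{P.local}
Let $u_0\in C^\infty(\Ob)\cap H$ and $f\in C^\infty(\Ob\times[0,1],\RR^n)$. There are $T_0>0$ and $(V,P)\in C^\infty(\Ob\times[0,T_0])$ such that $V(t)\in H$, $V(0)=u_0$ and
\[
\partial_tV+\Div(V\otimes V)+\nabla P=f\,.
\]
The time $T_0$ and a Lipschitz constant $L$ for $V$ on $\Ob\times[0,T_0]$ can be chosen to depend only on $\Omega$ and on upper bounds for $\norm{u_0}_{H^3}$ and $\sup_t\norm{f(t)}_{H^3}$.
\end{proposition}

Suppose that $f=-\Div S$, with $S$ symmetric and trace-free. Given a function $\rho\geq0$ and a vector field~$G$, consider the state
\begin{equation}\label{E.ansatz}
\begin{aligned}
v&:=V\,,& M&:=V\otimes V+P\Id+S\,,\\
E&:=\tfrac12|V|^2+\rho\,,&\qquad F&:=\big(\tfrac12|V|^2+P\big)V+G\,.
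\end{aligned}
\end{equation}
It satisfies $\partial_tv+\Div M=0$, and a direct computation gives
\begin{gather}
R=S+\tfrac2n\rho\Id\,,\qquad\varphi=G-\rho V-SV\,,\label{E.ansatzR}\\
\partial_tE+\Div F=\partial_t\rho-V\cdot\Div S+\Div G\,.\notag
\end{gather}
Hence~\eqref{E.ansatz} is a subsolution provided that
\begin{equation}\label{E.conditions}
\Div G=V\cdot\Div S-\partial_t\rho\,,\qquad G\cdot\nu|_{\partial\Omega}\geq0\,,\qquad|S|\leq\frac\rho n\,,\qquad|G|\leq C\rho\,.
\end{equation}
Throughout, matrices are measured in the operator norm.

\subsection{A turbulent spot at the wall}\label{SS.spot}
The following lemma is the heart of the paper.

\begin{lemma}\label{L.spot}
Let $u_0\in C^\infty(\Ob)\cap H$ and $x_0\in\partial\Omega$, with $u_0(x_0)\neq0$. For all small enough $t_1>0$ there is a subsolution of the form~\eqref{E.ansatz} on $\Ob\times[0,3t_1]$ such that:
\begin{enumerate}[\rm(i)]
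\item $V(0)=u_0$, $\rho(\cdot,0)=0$ and $|V-u_0|\leq Ct_1$, with $C$ independent of~$t_1$.
\item For $0<t\leq t_1/4$, $\rho(\cdot,t)$ is supported in $\{|x-x_0|\leq3t^3\}$ and $\int_{\partial\Omega}G\cdot\nu>0$.
\item For $t\geq3t_1/4$, $S$ and $G$ vanish, and $\rho$ is independent of time and not identically zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a:=|u_0(x_0)|$, $\bt:=u_0(x_0)/a$ and $\nu_0:=\nu(x_0)$. The vectors $\bt$ and $\nu_0$ are orthonormal. We take a smooth function $\tau(t)$ with $0\leq\tau'\leq1$ that equals $t$ on $[0,t_1/4]$ and is constant for $t\geq t_1/2$. We also take a smooth cutoff $0\leq\zeta(t)\leq1$ that equals $1$ on $[0,t_1/2]$ and vanishes for $t\geq3t_1/4$. Thus $\tau\leq t_1$ and $\tau'\leq\zeta$. We set
\[
s:=e^{-1/\tau}\,,\qquad r:=\tau^3\,,\qquad y:=x_0+r\nu_0\,,\qquad\xi:=\frac{x-y}r\,.
\]
The point $y$ lies outside~$\Omega$. Let $\beta(\xi):=B(|\xi|)$, where $B(\varrho):=\exp(-1/(4-\varrho^2))$ for $\varrho<2$ and $B(\varrho):=0$ otherwise. Observe that
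\begin{equation}\label{E.beta}
\beta\leq16|\nabla\beta|\qquad\text{for }|\xi|\geq\tfrac12\,.
\end{equation}
We define
\[
\rho:=ns\,\beta(\xi)\,,\qquad S:=\zeta s\,\beta(\xi)\,(\bt\otimes\nu_0+\nu_0\otimes\bt)\,.
\]
Then $S$ is trace-free and $|S|\leq\rho/n$.

Since $s$ vanishes to infinite order as $t\to0$, both $\rho$ and $S$ are smooth up to $t=0$, and their spatial derivatives of any given order are bounded independently of~$t_1$. We apply Proposition~\ref{P.local} with $f=-\Div S$. The constants $T_0$ and $L$ do not depend on~$t_1$, so we may assume that $3t_1\leq T_0$, and (i) holds. In the rest of the proof $t_1$ is small and the constants are independent of it.

Let $Q_t:=\{x\in\Ob:|\xi|<2\}$. On this set $|x-x_0|<3r$, so the smoothness of the boundary gives $(x-x_0)\cdot\nu_0\leq Cr^2$. Therefore,
\begin{equation}\label{E.geom}
\xi\cdot\nu_0\leq-\tfrac12\quad\text{on }Q_t\,,\qquad\xi\cdot\nu(x)<0\quad\text{on }Q_t\cap\partial\Omega\,.
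\end{equation}
As $\nabla\beta=-|\nabla\beta|\,\xi/|\xi|$, it follows that $\nu_0\cdot\nabla\beta\geq\frac14|\nabla\beta|$ on~$Q_t$. Moreover, $V(x_0,t)\cdot\nu_0=0$ for all~$t$ and $V$ is $L$-Lipschitz, so on $Q_t$ we have $V\cdot\bt\geq a/2$ and $|V\cdot\nu_0|\leq3Lr$. Hence
\[
V\cdot\Div S=\frac{\zeta s}r\Big[(V\cdot\bt)\,\nu_0\cdot\nabla\beta+(V\cdot\nu_0)\,\bt\cdot\nabla\beta\Big]\geq\frac a{10}\,\frac{\zeta s}r\,|\nabla\beta|\,.
\]
On the other hand, $s'=\tau'\tau^{-2}s$ and $|\partial_t\xi|\leq3r'/r=9\tau'/\tau$ on~$Q_t$. By~\eqref{E.beta},
\[
|\partial_t\rho|\leq C\tau'\tau^{-2}s\,|\nabla\beta|\leq Ct_1\frac{\zeta s}r\,|\nabla\beta|\,.
\]
We conclude that the function $D:=V\cdot\Div S-\partial_t\rho$ satisfies
\begin{equation}\label{E.D}
\frac a{20}\,\frac{\zeta s}r\,|\nabla\beta|\leq D\leq C\,\frac{\zeta s}r\,|\nabla\beta|\qquad\text{on }\Ob\,.
\end{equation}

It remains to send the surplus $D$ to the wall. Extending $V$ smoothly, we regard $D(\cdot,t)$ as a smooth function on~$\RR^n$ supported in $\{|\xi|\leq2\}$. For $x\in\Ob$ we set
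\[
G(x,t):=-(x-y)\int_1^\infty D\big(y+\varrho(x-y),t\big)\,\varrho^{n-1}\,d\varrho\,.
\]
This field vanishes outside~$Q_t$, and it is smooth up to $t=0$ for the same reason as~$\rho$. Its divergence is
\[
\Div G=-\int_1^\infty\partial_\varrho\big[\varrho^nD(y+\varrho(x-y),t)\big]\,d\varrho=D\,.
\]
By~\eqref{E.geom}, a ray issuing from~$y$ can only cross $\partial\Omega\cap Q_t$ inwards. So if $x\in Q_t$, the points $y+\varrho(x-y)$ with $\varrho\geq1$ remain in $\Ob$ as long as they are in $\{|\xi|<2\}$, and~\eqref{E.D} applies to them. It follows from~\eqref{E.geom} that $G\cdot\nu\geq0$ on~$\partial\Omega$, with strict inequality on $Q_t\cap\partial\Omega$ when $\zeta(t)>0$. Finally, since $\frac12\leq|\xi|<2$ on $Q_t$ and $B$ is nonincreasing,
\[
|G|\leq Cs\int_1^4|B'(\varrho|\xi|)|\,d\varrho\leq CsB(|\xi|)\leq C\rho\,.
\]
This proves~\eqref{E.conditions}. Properties (ii) and (iii) follow from the construction.
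\end{proof}

\subsection{Transport of turbulent energy}\label{SS.transport}
We say that a pair $(\rho,G)\in C^\infty(\Ob\times[0,1])$ is a {\em transport}\/ from $\rho(\cdot,0)$ to $\rho(\cdot,1)$ if $G=0$ for $t$ near $0$ and~$1$, and
\[
\rho\geq0\,,\qquad\partial_t\rho+\Div G=0\,,\qquad G\cdot\nu|_{\partial\Omega}\geq0\,,\qquad|G|\leq C\rho
\]
for some constant~$C$. Sums of transports are transports, and the time interval can be changed by rescaling. By~\eqref{E.conditions}, a transport and a classical solution define a subsolution of the form~\eqref{E.ansatz} with $S=0$.

\begin{lemma}\label{L.transport}
Any nonnegative $\rho_0\in C^\infty(\Ob)$ that is not identically zero can be transported to a function that is positive on~$\Ob$. Any positive constant can be transported to zero.
\end{lemma}

\begin{proof}
Let us call a smooth curve $X:[0,1]\to\RR^n$ outgoing if $X'(\sigma)\cdot\nu(X(\sigma))>0$ whenever $X(\sigma)\in\partial\Omega$. By compactness, there is then some $r>0$ such that $X'(\sigma)\cdot\nu(z)>0$ for all $z\in\partial\Omega$ with $|z-X(\sigma)|\leq r$. Fix a smooth nondecreasing function $\sigma(t)$ that equals $0$ near $t=0$ and $1$ near $t=1$. If $b\geq0$ is smooth and supported in $B(0,r)$, the following pair is a transport:
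\[
\rho:=b\big(x-X(\sigma(t))\big)\,,\qquad G:=\sigma'(t)\,X'(\sigma(t))\,\rho\,.
\]

For the first claim, take $z_0\in\Omega$ with $\rho_0(z_0)>0$. As $\Omega$ is connected, every point of $\Ob$ is the end of an outgoing curve that starts at~$z_0$. For each of these curves we choose $b$ as above, with $b(0)>0$ and with $b(\cdot-z_0)$ supported in $\{\rho_0>0\}$. Finitely many of the resulting transports add up to one whose final density is positive on~$\Ob$. After multiplying by a small constant, its initial density is at most~$\rho_0$. We then add the difference as a time-independent density.

For the second claim, every $z\in\Ob$ is the starting point of an outgoing curve that ends outside~$\Ob$. We reduce the corresponding radius $r_z$ so that $B(X(1),r_z)$ does not meet~$\Ob$. Using a partition of unity, we write the constant on $\Ob$ as a finite sum of smooth nonnegative functions, each supported in some ball $B(z,r_z)$. It suffices to transport each of them along its curve.
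\end{proof}

\subsection{Gluing in time}\label{SS.glue}
We will use the generalized energy of~\cite{DS10},
\[
e(v,M):=\frac n2\,\lambda_{\max}\Big(v\otimes v-M+\frac{\tr M}n\Id\Big)\,.
\]
By~\eqref{E.derived}, the smallest eigenvalue of $R$ is $\frac2n(E-e(v,M))$. The function $e$ is convex, being a maximum of convex functions. It does not depend on the trace of~$M$, and it satisfies $e(v,v\otimes v)=\frac12|v|^2$ and
\begin{equation}\label{E.elip}
|e(v,M)-e(v',M')|\leq C(|v|+|v'|)|v-v'|+C|M-M'|\,.
\end{equation}

The next lemma connects any two classical solutions at an arbitrarily small cost in energy. The idea of producing smooth subsolutions by averaging the solutions that come from the Navier--Stokes equations goes back to~\cite{SW}. Here we keep the viscosity positive and average only in time, which avoids mollifying near the wall.

\begin{lemma}\label{L.glue}
Let $(V^\pm,P^\pm)$ be two classical solutions on $\Ob\times[0,\delta]$, and let $\cE$ be a number larger than $\cE_0:=\max_\pm\frac12\norm{V^\pm}_{L^2}^2$. There are $T>2\delta$ and $(v,M)\in C^\infty(\Ob\times[0,T])$ such that
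\[
v(t)\in H\,,\qquad\partial_tv+\Div M=0\,,\qquad\int_\Omega e(v,M)\,dx<\cE\quad\text{for all }t\,.
\]
Furthermore, $(v,M)$ equals $(V^-,V^-\otimes V^-+P^-\Id)$ for $t\leq\delta/4$. For $t\geq T-\delta/4$ it equals $(V^+,V^+\otimes V^++P^+\Id)$, evaluated at time $t-T+\delta$.
\end{lemma}

\begin{proof}
Let $\cV:=H\cap H^1_0(\Omega)$, with norm $\norm{\nabla\cdot}_{L^2}$, and let $0<h<\min\{1,\delta/8\}$. The constants below do not depend on~$h$.

Let $w^-$ and $w^+$ be Leray--Hopf solutions of the Navier--Stokes equations with no-slip conditions, viscosity~$h^2$, and initial data $V^-(\delta)$ and $-V^+(0)$, respectively; see~\cite[Chapter III]{TemamBook}. They are weakly continuous in~$H$ and satisfy
\begin{equation}\label{E.leray}
\frac12\norm{w^\pm(t)}_{L^2}^2+h^2\int_0^t\norm{\nabla w^\pm}_{L^2}^2\leq\cE_0\,.
\end{equation}
By Poincar\'e's inequality, there are times $t^\pm>0$ with $\norm{w^\pm(t^\pm)}_{L^2}\leq h^2$. We set $T:=2\delta+t^-+t^+$ and define $\bar v$ on $[0,T]$ by concatenating four pieces: $V^-$ on $[0,\delta]$, $w^-$ on $[0,t^-]$, $-w^+(t^+-\cdot)$ on $[0,t^+]$, and $V^+$ on $[0,\delta]$. On the first and last pieces we let $\bar M:=V^\pm\otimes V^\pm+P^\pm\Id$. On the second and third ones we let
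\[
\bar M:=\bar v\otimes\bar v\mp h^2(\nabla\bar v+\nabla\bar v^t)\,,
\]
with the minus sign on the second piece. Since $H^1\subset L^4$, we have $\bar M\in L^1(0,T;L^2)$. As a $\cV'$-valued distribution, $\partial_t\bar v+\Div\bar M$ is a Dirac mass at $t=\delta+t^-$. Its coefficient is the jump of~$\bar v$, whose $L^2$ norm is at most~$2h^2$.

Let $(v_h,M_h)$ be the convolution of $(\bar v,\bar M)$ in time with a nonnegative mollifier supported in $(-h,h)$. It is a smooth map from $I:=[\delta/8,T-\delta/8]$ to $H\times L^2$, and
\[
\norm{\partial_tv_h+\Div M_h}_{\cV'}\leq Ch\,.
\]
On the two viscous pieces we have $e(\bar v,\bar M)\leq\frac12|\bar v|^2+Ch^2|\nabla\bar v|$. By Jensen's inequality, the Cauchy--Schwarz inequality and~\eqref{E.leray},
\[
\int_\Omega e(v_h,M_h)\leq\cE_0+Ch^2h^{-1/2}\sum_\pm\Big(\int_0^\infty\norm{\nabla w^\pm}_{L^2}^2\Big)^{1/2}\leq\cE_0+Ch^{1/2}\,.
\]

Next we project $v_h$ onto finitely many Stokes eigenfunctions, and $M_h$ onto finitely many elements of an orthonormal basis of symmetric matrix fields that are smooth on~$\Ob$. This gives a smooth pair $(v',M')$ at distance at most $h$ from $(v_h,M_h)$ in $C^1(I,H\times L^2)$. Let $0\leq\chi(t)\leq1$ be a smooth cutoff that is supported in $[\delta/4,T-\delta/4]$, equals $1$ on $[\delta/2,T-\delta/2]$ and satisfies $|\chi'|\leq C/\delta$. We put
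\[
(v,M''):=\chi\,(v',M')+(1-\chi)(\bar v,\bar M)\,,\qquad g:=\partial_tv+\Div M''\,.
\]
These fields are smooth on $\Ob\times[0,T]$. On the support of $\chi'$ only the classical pieces are involved, so $\norm{v'-\bar v}_{L^2}\leq Ch$ there. Using convexity and~\eqref{E.elip}, we obtain
\[
\norm{g}_{\cV'}\leq Ch\,,\qquad\int_\Omega e(v,M'')\leq\cE_0+Ch^{1/2}\,.
\]

Finally, at each time we solve the Stokes problem
\[
-\Delta z+\nabla\pi=g\,,\qquad\Div z=0\,,\qquad z|_{\partial\Omega}=0\,,\qquad\int_\Omega\pi=0\,.
\]
The solution is smooth on $\Ob\times[0,T]$ and satisfies $\norm{\nabla z}_{L^2}\leq\norm{g}_{\cV'}$; see~\cite[Chapter I]{TemamBook}. It vanishes at the times when $g$ does, in particular for $t\notin[\delta/4,T-\delta/4]$. The matrix
\[
M:=M''+\nabla z+\nabla z^t-\pi\Id
\]
satisfies $\partial_tv+\Div M=0$ and $\int_\Omega e(v,M)\leq\cE_0+Ch^{1/2}$. The lemma follows by taking $h$ small.
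\end{proof}

\subsection{Proof of Theorem~\ref{T.sub}}\label{SS.assemble}
The subsolution is built on four consecutive time intervals.

On $[0,t_1]$ we take the subsolution of Lemma~\ref{L.spot}. We choose $t_1$ so small that $\norm{V(t_1)}_{L^2}>\norm{u_1}_{L^2}$. Note that $V$ is a classical solution on $[t_1,3t_1]$.

On $[t_1,2t_1]$ we use~\eqref{E.ansatz} with this~$V$, with $S=0$, and with a transport from $\rho(\cdot,t_1)$ to a positive function $\rho^-\in C^\infty(\Ob)$, given by Lemma~\ref{L.transport}. At time $2t_1$ the total energy is
\[
\cE:=\frac12\norm{V(2t_1)}_{L^2}^2+\int_\Omega\rho^->\frac12\norm{V(2t_1)}_{L^2}^2>\frac12\norm{u_1}_{L^2}^2\,.
\]

For the third interval, we use Proposition~\ref{P.local} and time reversal to find $\delta\in(0,t_1]$ and a classical solution $V_1$ on $[-2\delta,0]$ with $V_1(0)=u_1$. We apply Lemma~\ref{L.glue} to $V^-:=V(2t_1+\cdot)$ and $V^+:=V_1(\cdot-2\delta)$. This gives $(v,M)$ on an interval that we translate so that it starts at~$2t_1$. We translate $V^\pm$ accordingly. It remains to define $E$ and~$F$.

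Since $e(v,M)$ is continuous and $\int_\Omega e(v,M)<\cE$, there is a smooth function $E^0$ with $E^0>e(v,M)$ on~$\Ob$ and $\int_\Omega E^0=\cE$ at all times. Let $\rho^+>0$ be the constant such that $\frac12\norm{u_1}_{L^2}^2+\rho^+|\Omega|=\cE$. Let $0\leq\zeta^\pm(t)\leq1$ be smooth cutoffs that equal $1$ near the corresponding endpoint of the interval and vanish at distance at least $\delta/4$ from it. We define
\begin{align*}
E&:=(1-\zeta^--\zeta^+)E^0+\sum_\pm\zeta^\pm\big(\tfrac12|V^\pm|^2+\rho^\pm\big)\,,\\
F^0&:=\sum_\pm\zeta^\pm\big(\tfrac12|V^\pm|^2+P^\pm\big)V^\pm\,.
\end{align*}
Then $E>e(v,M)$, $\int_\Omega E=\cE$ and $F^0\cdot\nu=0$. Hence the Neumann problem
\[
\Delta q=-\partial_tE-\Div F^0\,,\qquad\partial_\nu q=0\,,\qquad\int_\Omega q=0
\]
has a smooth solution, which vanishes near both endpoints of the interval. We set $F:=F^0+\nabla q$. The Reynolds stress is positive definite on a compact set, so~\eqref{E.tame} holds. Near the endpoints, the state has the form~\eqref{E.ansatz} with $S=0$, $G=0$ and $\rho=\rho^\pm$.

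On a last interval of length $\delta$ we use~\eqref{E.ansatz} with the restriction of $V_1$ to $[-\delta,0]$, with $S=0$, and with a transport from $\rho^+$ to zero.

Near each of the three junctions, the states on both sides are given by the same formula. So they define a smooth subsolution, which has the required properties by Lemma~\ref{L.spot}.\qed

\section{Proof of Theorem~\ref{T.ci}}\label{S.ci}

Theorem~\ref{T.ci} is obtained by iterating a proposition that we state in Subsection~\ref{SS.iter}. The limit is taken in Subsection~\ref{SS.limit}. In this section and the next one, the quantities~\eqref{E.derived} associated with a state $Z'$ or $Z_j$ carry the same prime or index.

\subsection{The iterative process}\label{SS.iter}

\begin{definition}\label{D.pert}
A {\em perturbation}\/ in a bounded open set $\cU\subset\RR^n\times\RR$ is a bounded Borel state $W=(\tilde v,\tilde M,\tilde E,\tilde F)$ that vanishes outside $\cU$ and satisfies
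\begin{align*}
\int\tilde v(t)\cdot\nabla\psi(t)\,dx&=0\,,\\
\int\tilde v(t)\cdot\Phi(t)\,dx&=\int_{-\infty}^t\!\int\big(\tilde v\cdot\partial_t\Phi+\tilde M:\nabla\Phi\big)\,,\\
\int\tilde E(t)\,\psi(t)\,dx&=\int_{-\infty}^t\!\int\big(\tilde E\,\partial_t\psi+\tilde F\cdot\nabla\psi\big)
\end{align*}
for every $t\in\RR$ and all smooth functions $\psi$ and vector fields $\Phi$ on $\RR^n\times\RR$.
\end{definition}

Perturbations form a vector space, which is closed under bounded pointwise convergence. It contains all the solutions in $C^\infty_c(\cU)$ of
\begin{equation}\label{E.linear}
\Div\tilde v=0\,,\qquad\partial_t\tilde v+\Div\tilde M=0\,,\qquad\partial_t\tilde E+\Div\tilde F=0\,.
\end{equation}

\begin{proposition}\label{P.iter}
Let $Z$ be as in Theorem~\ref{T.ci} and let $\delta\in C^\infty(\cU)$ satisfy $0<\delta\leq c_0\rho/4$. There is a smooth and bounded state $Z'$ on~$\cU$ such that $Z'-Z$, extended by zero, is a perturbation and
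\begin{gather*}
|v'-v|\leq C\Big(\rho^{1/2}+\frac{|\varphi|}\rho\Big)\,,\qquad|p'-p|\leq\delta\,,\\
|R'-\delta\Id|\leq\frac\delta2\,,\qquad|\varphi'|\leq\delta^{3/2}\,.
\end{gather*}
The constant $C$ depends only on $n$ and~$c_0$.
\end{proposition}

\subsection{Passing to the limit}\label{SS.limit}
We may assume that $c_0\leq2/(3n)$. Let $\delta_j:=(c_0/8)^j\rho$ and $Z_0:=Z$. We define $Z_j$ by applying Proposition~\ref{P.iter} to $Z_{j-1}$ with $\delta=\delta_j$. This is possible at every step, because the conclusions of the proposition give, for $j\geq1$,
\[
\frac n4\delta_j\leq\rho_j\leq\frac{3n}4\delta_j\,,\qquad R_j\geq c_0\rho_j\Id\,,\qquad\delta_{j+1}\leq\frac{c_0}4\rho_j\,,\qquad\frac{|\varphi_j|}{\rho_j}\leq2\delta_j^{1/2}\,.
\]
In particular, $|v_{j+1}-v_j|\leq C\delta_j^{1/2}$ and $|p_{j+1}-p_j|\leq\delta_{j+1}$ for $j\geq1$. Since $\rho$ is bounded, $v_j$ and $p_j$ converge uniformly on~$\cU$, while $R_j$ and $\varphi_j$ tend uniformly to zero. Hence $Z_j-Z$ converges uniformly to a perturbation~$W$, which is continuous on~$\cU$. Summing the increments of the velocity gives~\eqref{E.cibound}.\qed

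\section{The perturbation step}\label{S.pert}

Here we prove Proposition~\ref{P.iter}. Following Nash~\cite{Nash}, we add oscillations in one direction at a time. As in~\cite{DS13}, their phases move with a locally frozen velocity. As in~\cite{Isett22,DK}, their third moment cancels the turbulent current. Plane waves are localized in Subsection~\ref{SS.waves}, and their effect on the state is computed in Subsection~\ref{SS.step}. The proof is completed in Subsection~\ref{SS.proofiter}.

\subsection{Localized plane waves}\label{SS.waves}
We fix orthonormal vectors $k,d\in\RR^n$ and write $\partial_k:=k\cdot\nabla$ and $\partial_d:=d\cdot\nabla$. Given $c\in\RR$, $\lambda\geq1$ and a function $f(x,t,\theta)$, we denote
\[
[f](x,t):=f\big(x,t,\lambda(k\cdot x-ct)\big)\,.
\]

\begin{lemma}\label{L.waves}
Let $\hat W=(bd,\hat M,\hat E,\hat F)$ be a state that depends smoothly on $(x,t,\theta)$, with $b$ scalar. Suppose that it is $1$-periodic with zero mean in~$\theta$, that it vanishes for $(x,t)$ outside a compact set $K\subset\cU$, and that
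\begin{equation}\label{E.cone}
\hat Mk=cb\,d\,,\qquad\hat F\cdot k=c\hat E\,.
\end{equation}
Then there is a smooth solution of~\eqref{E.linear}, supported in~$K$, that equals $[\hat W]+O(\lambda^{-1})$ uniformly as $\lambda\to\infty$.
\end{lemma}

\begin{proof}
Let $J$ denote the primitive in $\theta$ with zero mean. With $\nabla':=k\partial_k+d\partial_d$ and $\nabla^\perp:=d\partial_k-k\partial_d$, we set
\[
z:=\lambda^{-3}[J^3b]\,,\qquad\tilde v:=\nabla^\perp(\partial_k^2+\partial_d^2)z\,,\qquad\Sigma:=(\nabla'\otimes\nabla^\perp+\nabla^\perp\otimes\nabla')z\,.
\]
Then $\Div\tilde v=0$ and $\Div\Sigma=\tilde v$. Up to errors $O(\lambda^{-1})$, we have $\tilde v=[b]d$ and $-\partial_t\Sigma=c[b](k\otimes d+d\otimes k)$.

The matrix $\hat M_0:=\hat M-cb(k\otimes d+d\otimes k)$ satisfies $\hat M_0k=0$. Let $N:=\lambda^{-2}[J^2\hat M_0]$ and
\[
\Sigma_0:=\partial_k^2N-k\otimes\partial_k\Div N-\partial_k\Div N\otimes k+(\Div\Div N)\,k\otimes k\,.
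\]
This is an instance of the second order potentials used in~\cite{DS09,EPP}. The matrix $\Sigma_0$ is symmetric and divergence-free, and $\Sigma_0=[\hat M_0]+O(\lambda^{-1})$ because $\hat M_0k=0$. We take $\tilde M:=\Sigma_0-\partial_t\Sigma$.

Finally, with $z_1:=\lambda^{-1}[J\hat E]$ and $Y:=\lambda^{-1}[J(\hat F-c\hat Ek)]$, we take
\[
\tilde E:=\partial_kz_1\,,\qquad\tilde F:=-k\,\partial_tz_1+\partial_kY-k\Div Y\,.
\]
Then $\partial_t\tilde E+\Div\tilde F=0$. Since $\hat F-c\hat Ek$ is orthogonal to~$k$, these fields equal $[\hat E]$ and $[\hat F]$ up to $O(\lambda^{-1})$.
\end{proof}

\subsection{Oscillations in one direction}\label{SS.step}

\begin{lemma}\label{L.step}
Let $Z$ be a smooth and bounded state on~$\cU$, and let $\eta:\cU\to(0,1]$ be continuous. Let $a,\kappa\in C^\infty(\cU)$ be such that $A:=|a|(1+|\kappa|)$ is bounded. There is a smooth and bounded state $Z'$ on~$\cU$ such that $Z'-Z$ is a perturbation and
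\begin{gather*}
|v'-v|\leq CA+\eta\,,\qquad|p'-p|\leq\eta\,,\qquad|R'-R+a^2d\otimes d|\leq\eta\,,\\
\big|\varphi'-\varphi+\tfrac12\kappa a^3d\big|\leq CA\,|k\cdot Rd|+\eta\,.
\end{gather*}
The constant $C$ depends only on~$n$.
\end{lemma}

\begin{proof}
We start with an algebraic computation, in which $a$ is compactly supported and $c$ is a constant. Let $\Psi$ be the profile of Lemma~\ref{L.profile}, and put
\[
w:=a\Psi(\kappa,\theta)\,d\,,\qquad\sigma:=k\cdot v-c\,,\qquad v_c:=v-\sigma k\,.
\]
Then $|w|\leq CA$ and $k\cdot v_c=c$. We define $\hat W:=(w,\hat M,\hat E,\hat F)$ by
\begin{align*}
\hat M&:=v_c\otimes w+w\otimes v_c+w\otimes w-a^2d\otimes d\,,\\
\hat E&:=v\cdot w+\tfrac12(|w|^2-a^2)\,,\\
\hat F&:=\hat Ev_c+(E+\hat E+p)w+Rw-(k\cdot Rw)k-a^2\big(d\cdot(v+w)\big)d-\tfrac12\kappa a^3d\,.
\end{align*}
The mean of $\hat Ew$ in $\theta$ is $a^2(d\cdot v)d+\frac12\kappa a^3d$, so $\hat W$ has zero mean. It also satisfies~\eqref{E.cone}. Substituting into~\eqref{E.derived}, we find that the state $Z+\hat W$ has velocity $v+w$ and pressure~$p$, and that its stress and current are
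\begin{align}
&R-a^2d\otimes d-\sigma(k\otimes w+w\otimes k)\,,\label{E.newR}\\
&\varphi-\tfrac12\kappa a^3d-(k\cdot Rw)k+\sigma\Big(\tfrac12(|w|^2+a^2)k+(k\cdot v)w\Big)\,.\label{E.newphi}
\end{align}
By Lemma~\ref{L.waves}, we can add to $Z$ a smooth perturbation, supported in $\supp a$, that produces these changes up to an error which is as small as we wish in the uniform norm.

We now treat the general case. Let $\Lambda\geq1$ be an upper bound for $A$ and~$|v|$, and let $\varepsilon\in(0,1)$. Each point of $\cU$ has a relatively compact neighborhood on which $|k\cdot v-c|\leq\varepsilon\eta$ for some constant~$c$. As $\cU$ has covering dimension $n+1$, this cover has a locally finite refinement of multiplicity at most $n+2$. Thus there are constants $c_l$ and a locally finite family $\chi_l\in C^\infty_c(\cU,[0,1])$, $l\geq1$, such that
\[
\sum_l\chi_l^2=1\,,\qquad|k\cdot v-c_l|\leq\varepsilon\eta\quad\text{on }\supp\chi_l\,,
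\]
and no point belongs to more than $n+2$ supports. By H\"older's inequality, the smooth function $\omega:=\sum_l\chi_l^3$ is at least $(n+2)^{-1/2}$.

For $l=1,2,\dots$, we apply the previous construction to the state obtained so far, with $(a,\kappa,c)$ replaced by $(\chi_la,\kappa/\omega,c_l)$. We take the frequency so large that the localization errors in $v$, $p$, $R$ and $\varphi$ are at most~$\varepsilon\eta$. Each point is affected at most $n+2$ times.

Since $k\cdot w=0$, each step changes $k\cdot v$ by at most $\varepsilon\eta$. Therefore $|\sigma|\leq(n+3)\varepsilon\eta$ on the support of every step, and the terms that contain $\sigma$ in~\eqref{E.newR} and~\eqref{E.newphi} are bounded by $C\Lambda^2\varepsilon\eta$. By~\eqref{E.newR}, each step then changes $k\cdot Rd$ by at most $C\Lambda^2\varepsilon\eta$. The main terms add up to
\[
\sum_l(\chi_la)^2=a^2\,,\qquad\sum_l\frac\kappa\omega(\chi_la)^3=\kappa a^3\,.
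\]
We obtain the claimed estimates with $C\Lambda^3\varepsilon\eta$ in place of~$\eta$, and we choose $\varepsilon$ accordingly. The sum of all the perturbations is locally finite, so $Z'$ is smooth. The partial sums are uniformly bounded, so $Z'-Z$ is a perturbation.
\end{proof}

\subsection{Proof of Proposition~\ref{P.iter}}\label{SS.proofiter}
The term $k\cdot Rd$ in Lemma~\ref{L.step} forces us to proceed in two stages: we first make the stress isotropic, and only then cancel the current. In all the applications of the lemma we take $\eta:=\varepsilon\min\{1,\delta^{3/2}\}$, where $\varepsilon\in(0,1)$ is a constant to be chosen. Note that $\eta\leq\varepsilon\delta^j\leq\rho^j$ for $j\in\{\frac12,1,\frac32\}$. The constants below depend only on $n$ and~$c_0$.

The matrix $R/\rho-\frac12c_0\Id$ takes values in a compact set of positive definite matrices that depends only on $n$ and~$c_0$. By Lemma~\ref{L.nash},
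\[
R-\frac{c_0}2\rho\Id=\sum_{j=1}^Na_j^2\,d_j\otimes d_j\,,
\]
with $a_j\in C^\infty(\cU)$ and $|a_j|\leq C\rho^{1/2}$. We apply Lemma~\ref{L.step} $N$ times, with $d=d_j$, $a=a_j$, $\kappa=0$ and any unit vector $k\perp d_j$. During this process the stress remains bounded by~$C\rho$. The resulting state $Z_1$ satisfies
\begin{gather*}
|v_1-v|\leq C\rho^{1/2}\,,\qquad|p_1-p|\leq C\eta\,,\\
\Big|R_1-\frac{c_0}2\rho\Id\Big|\leq C\eta\,,\qquad|\varphi_1|\leq|\varphi|+C\rho^{3/2}\,.
\end{gather*}

Let now $a:=(\frac12c_0\rho-\delta)^{1/2}$, which is smooth and comparable to~$\rho^{1/2}$. For $i=1,\dots,n$ we apply Lemma~\ref{L.step} with this~$a$, with $d$ the coordinate vector~$e_i$, with $k$ another coordinate vector, and with $\kappa:=2a^{-3}\varphi_1\cdot e_i$. In each of these steps
\[
A\leq a+\frac{2|\varphi_1|}{a^2}\leq C\Big(\rho^{1/2}+\frac{|\varphi|}\rho\Big)\leq C\Lambda\,,\qquad\Lambda:=1+\sup_{\cU}\Big(\rho^{1/2}+\frac{|\varphi|}\rho\Big)\,.
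\]
The off-diagonal entries of the stress remain bounded by~$C\eta$, so $|k\cdot Rd|\leq C\eta$ in each step. The final state $Z'$ satisfies the claimed bound for $v'-v$, together with
\[
|p'-p|+|R'-\delta\Id|\leq C\eta\,,\qquad|\varphi'|\leq C\Lambda\eta\,.
\]
It suffices to take $\varepsilon$ small in terms of $n$, $c_0$ and~$\Lambda$.\qed

\section{Proof of Theorem~\ref{T.main}}\label{S.main}

Let $Z=(v,M,E,F)$ be the subsolution given by Theorem~\ref{T.sub}, and let
\[
\cU:=\{(x,t)\in\Omega\times(0,T):\rho(x,t)>0\}\,.
\]
Theorem~\ref{T.ci} provides a perturbation $W$ in~$\cU$. Let $u$ and $p$ be the velocity and the pressure of $Z+W$, which are bounded. At the points of $\Omega\times[0,T]$ outside~$\cU$ we have $W=0$ and $\rho=0$. Hence the stress and the current of $Z+W$ vanish at every point of $\Omega\times[0,T]$, that is,
\[
Z+W=\Big(u,\;u\otimes u+p\Id,\;\frac{|u|^2}2,\;\Big(\frac{|u|^2}2+p\Big)u\Big)\,.
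\]

We now add the identities of Definition~\ref{D.pert} to those obtained by integrating by parts in Definition~\ref{D.sub}. The first identity shows that $u(t)\in H$ for every~$t$. The second one shows that $u$ is weakly continuous in time and that $(u,p)$ solves the Euler equations in the sense of distributions. The third one gives~\eqref{E.balance} with $\mu:=F\cdot\nu\geq0$, and therefore~\eqref{E.lei}. Taking $\psi=1$ we get
\begin{equation}\label{E.energy}
\frac12\norm{u(t)}_{L^2}^2=\int_\Omega E(x,t)\,dx=\frac12\norm{u_0}_{L^2}^2-\int_0^t\!\!\int_{\partial\Omega}\mu\,.
\end{equation}
The energy is thus continuous, so $u\in C([0,T],H)$ and $u$ is suitable. Since $u=v$ outside~$\cU$, the initial and final conditions and property~(iii) follow from Theorem~\ref{T.sub}. Property~(ii) follows from~\eqref{E.energy}, as $\int_{\partial\Omega}\mu>0$ for small $t>0$.\qed

\begin{proof}[Proof of Remark~\ref{R.continuous}]
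We apply Theorem~\ref{T.ci} to the state $(v,M,E,F-\varphi)$ instead. It has the same stress as~$Z$ and no turbulent current. As before, we obtain a bounded weak solution $u$ that equals $v$ outside~$\cU$. It satisfies~\eqref{E.energy} because $\int\tilde E(t)\,dx=0$ for every perturbation. Now~\eqref{E.cibound} reads $|u-v|\leq C\rho^{1/2}$. Since $u$ is continuous on~$\cU$ and $\rho$ vanishes on the rest of $\Omega\times[0,T]$, we conclude that $u$ is continuous in $\Omega\times[0,T]$.
\end{proof}

\section{Global existence and weak--strong uniqueness}\label{S.app}

In this last section we derive the two applications. Both use the following construction. Let $V$ be a classical solution that is not identically zero on $\partial\Omega$ at some time $t_0\geq0$. We define $u^{t_0}$ by concatenating three pieces: the restriction of $V$ to $[0,t_0]$, the solution of Theorem~\ref{T.main} that joins $V(t_0)$ to $u_1=0$, and the zero solution.

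Each piece is continuous in~$H$ and satisfies~\eqref{E.balance}, with $\mu=0$ for the first and the last one. Hence $u^{t_0}$ is a suitable weak solution on $[0,\infty)$. Its energy equals that of $V(0)$ for $t\leq t_0$ and is strictly smaller for $t>t_0$.

\subsection{Proof of Theorem~\ref{T.global}}
If $u_0$ slips, then by continuity there is an interval of times $t_0$ at which the classical solution is not identically zero on the wall. The corresponding solutions $u^{t_0}$ have different energy profiles, so they are distinct.

The data that vanish on $\partial\Omega$ form a closed subspace of $C^\infty(\Ob)\cap H$, and all the other data slip. It remains to see that this subspace is proper. Let $f\in C^\infty(\Ob)$ satisfy $f=0$ and $\nabla f=\nu$ on~$\partial\Omega$, and let $\mathcal A\neq0$ be a constant skew-symmetric matrix. The field $\mathcal A\nabla f$ is divergence-free, and its boundary value $\mathcal A\nu$ is tangent and not identically zero.\qed

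\subsection{Proof of Theorem~\ref{T.ws}}
It is clear that (b) implies (c) and~(d). If (a) fails, then $V$ is not identically zero on $\partial\Omega$ at some time $t_0<T$, and $u^{t_0}$ shows that (c) fails. Using Remark~\ref{R.continuous} in the definition of~$u^{t_0}$, we see that (d) fails too.

Let us finally assume (a) and prove~(b). The point is that $V$ can be used as a test field, which we show with a boundary corrector as in~\cite{Kato}. In a collar of~$\partial\Omega$, let $h$ denote the distance to the boundary. The $(n-1)$-form $\iota_V\,dx$ is closed and vanishes at $h=0$. Integrating along the normal segments, we can write it as $d\alpha$, where $\alpha:=\int_0^h\iota_{\partial_h}\iota_V\,dx$ is smooth. By~(a), $|\alpha|+|\partial_t\alpha|\leq Ch^2$ and $|\nabla\alpha|\leq Ch$.

Take a smooth function $\zeta$ that equals $1$ near~$0$ and vanishes on $[1,\infty)$. For small $\varepsilon>0$, we define $V_\varepsilon$ by
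\[
\iota_{V_\varepsilon}\,dx:=\iota_V\,dx-d\big(\zeta(h/\varepsilon)\alpha\big)\,.
\]
This field is divergence-free, is compactly supported in~$\Omega$, and equals $V$ at distance at least $\varepsilon$ from the wall. Moreover, $V_\varepsilon$, $\nabla V_\varepsilon$ and $\partial_tV_\varepsilon$ are bounded uniformly in~$\varepsilon$.

Let $u$ be an admissible weak solution with $u(0)=V(0)$. We test the equation with~$V_\varepsilon$ on $[0,t]$, which is allowed by weak continuity. Letting $\varepsilon\to0$, dominated convergence gives
\begin{align*}
\int_\Omega u(t)\cdot V(t)-\norm{V(0)}_{L^2}^2&=\int_0^t\!\!\int_\Omega\big(u\cdot\partial_tV+u\otimes u:\nabla V\big)\\
&=\int_0^t\!\!\int_\Omega(u-V)\otimes(u-V):\nabla V\,.
\end{align*}
In the second equality we used the Euler equations for~$V$ and the fact that $u$ and $V$ are orthogonal to gradients. Since $\norm{u(t)}_{L^2}\leq\norm{V(0)}_{L^2}=\norm{V(t)}_{L^2}$, we deduce that
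\[
\norm{u(t)-V(t)}_{L^2}^2\leq2\norm{\nabla V}_{L^\infty}\int_0^t\norm{u-V}_{L^2}^2\,.
\]
By Gr\"onwall's inequality, $u=V$.\qed

\appendix

\section{Two auxiliary lemmas}

The first lemma provides profiles with a prescribed third moment.

\begin{lemma}\label{L.profile}
There is a smooth function $\Psi(\kappa,\theta)$ on $\RR\times\RR$, $1$-periodic in~$\theta$, such that $|\Psi|\leq C(1+|\kappa|)$ and
\[
\int_0^1\Psi\,d\theta=0\,,\qquad\int_0^1\Psi^2\,d\theta=1\,,\qquad\int_0^1\Psi^3\,d\theta=\kappa\,.
\]
\end{lemma}

\begin{proof}
Take $g\in C^\infty_c((0,\frac12))$ with $\int g=0$, $\int g^2=1$ and $\gamma:=\int g^3>0$. Let $m:=1+4\kappa^2/\gamma^2$. The map $\vartheta\mapsto\cos^3\vartheta-\sin^3\vartheta$ is a diffeomorphism from $(0,\frac\pi2)$ onto $(-1,1)$. So there is a smooth function $\vartheta(\kappa)$ such that $\gamma\sqrt m\,(\cos^3\vartheta-\sin^3\vartheta)=\kappa$. For $\theta\in[0,1]$ we set
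\[
\Psi(\kappa,\theta):=\sqrt m\,\Big[\cos\vartheta\;g(m\theta)-\sin\vartheta\;g\big(m(\theta-\tfrac12)\big)\Big]\,.
\]
The two terms have disjoint supports in $(0,1)$, and the claim follows by a change of variables.
\end{proof}

The second one is the decomposition into rank-one matrices of Nash~\cite{Nash}. We recall the short proof.

\begin{lemma}\label{L.nash}
Let $\mathcal K$ be a compact set of positive definite matrices. There are unit vectors $d_1,\dots,d_N$ and smooth functions $\gamma_j$ on a neighborhood of~$\mathcal K$ such that $R=\sum_j\gamma_j(R)^2\,d_j\otimes d_j$ for all $R\in\mathcal K$.
\end{lemma}

\begin{proof}
Take a basis of the space of symmetric matrices of the form $\{f_i\otimes f_i\}$, and let $Q$ be its sum, which is positive definite. Given $R_0\in\mathcal K$, the vectors $R_0^{1/2}Q^{-1/2}f_i$ define another such basis, whose sum is~$R_0$. The coordinates in this basis are positive near~$R_0$, so they have smooth square roots there. We cover $\mathcal K$ by finitely many of these neighborhoods and multiply the square roots by cutoffs whose squares add up to one.
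\end{proof}

\end{document}
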